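# UNIFORM ARITHMETICITY OF MONODROMY GROUPS VIA PICARD–LEFSCHETZ REFLECTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cyclic covers of $\mathbb P^n$ of degree $d\ge3$ branched, with arbitrary multiplicities, along $m$ hyperplanes in general position. We prove that there is an absolute constant $N$ such that the monodromy group on a primitive eigenspace of the middle cohomology is arithmetic whenever $m\ge N$ and $2\le n\le m-4$. The constant depends neither on $d$ nor on the multiplicities. The theorem therefore covers monodromy groups without unipotent elements, and a single space of arrangements yields cocompact higher rank lattices over fields of unbounded degree. The main ingredient is an exact way of adding intersection numbers of vanishing cycles in dimension at least two.

## 1. Introduction

The monodromy group of a family of projective varieties is *arithmetic* if it has finite index in the integral points of its Zariski closure. Griffiths and Schmid [4] asked whether this always holds. Deligne and Mostow [3] found counterexamples among the cyclic covers of $\mathbb P^1$.

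We consider the higher dimensional covers
$$X:\quad y^d=\ell_1^{a_1}\cdots\ell_m^{a_m},\qquad 0<a_j<d,\quad d\mid\textstyle\sum a_j ,$$
where $(\ell_1,\dots,\ell_m)$ runs over the space $\widetilde{\mathfrak M}$ of linear forms on $\mathbb P^n$ in general position. Their periods are the Aomoto–Gelfand hypergeometric functions of type $(n+1,m)$. The following is a special case of our main result, Theorem 2.1.

**Theorem 1.1.** There is an absolute constant $N$ with the following property. Let $m\ge N$ and $2\le n\le m-4$, and let $d$ be any odd prime. For all multiplicities $a_j$, the monodromy group on the primitive part of $H^n(X,\mathbb Z)/\text{torsion}$ has finite index in the group of isometries commuting with the deck transformations.

For $n\ge2$, generators of the monodromy group were found by Matsumoto, Sasaki, Takayama and Yoshida [9]. For equal multiplicities, its Zariski closure was computed by Sheng, Xu and Zuo [14] in the Calabi–Yau case and by Xu [18] beyond it. Xu conjectured arithmeticity for double covers and pointed to the results in higher degree for $n=1$. These are due to Venkataramana [16, 17], for $a_j$ prime to $d$ and $m$ larger than about $2d$. They follow work of A'Campo [1] and McMullen [10], and were extended by Menet and Nguyen [11].

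The proofs in [11, 16, 17] rest on unipotent elements, which come from a proper subset of the $a_j$ with sum divisible by $d$. For fixed $m$ and large $d$ there is usually no such subset, and the hermitian form may be anisotropic. Our theorem includes this range.

**Corollary 1.2.** Fix $m\ge N$ and $2\le n\le m-4$. For every $d\ge m$, the monodromy group for the multiplicities $(1,\dots,1,d-m+1)$ is a cocompact arithmetic lattice of real rank at least two, defined over $\mathbb Q(\cos 2\pi/d)$. All these lattices are quotients of the one finitely generated group $\pi_1(\widetilde{\mathfrak M})$.

We do not compute $N$, and we do not treat $d=2$, where the group is symplectic or orthogonal. The case $m=n+3$ is dual to $n=1$, to which our method does not apply.

**Question 1.1.** Does Theorem 1.1 hold for $n=1$?

**Strategy of the proof:** Along a special locus, the eigenspace is the $n$-th exterior power of the eigenspace of a curve. For $n\ge2$ this gives many vanishing cycles whose intersection numbers factor, and are therefore easy to make zero. Arranged in a network, their reflections evaluate a prescribed polynomial as a sum over paths. This device is analogous to Valiant's path sums [15] and to linear combinations of unitaries [2]. We deduce a closure property: a vector of the right norm is a vanishing cycle if it differs from one by a fixed factor times a short polynomial in known quantities.

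A fixed number of hyperplanes only allows polynomials of bounded length. To iterate the construction, we must record the value of such a polynomial in a new vanishing cycle. This is made possible by a result on congruence subgroups, which we prove by von Staudt's construction. In this way we reach every element of $\mathbb Q(\zeta_d)$. A descent on an integral quadric then gives an arithmetic subgroup supported on a small subspace. We enlarge the subspace by an approximation argument modelled on Kneser's [7].

**Organisation of the paper:** Section 2 states the main result and recalls the geometry. Section 3 proves the closure property. Section 4 contains the algebraic results, and Section 5 completes the proof.

**Notation:**

- We put $t_j=\zeta_d^{a_j}$ and $E=\mathbb Q(\zeta_d)$. The ring of integers of $E$ is $\mathcal O$, and its real subfield is $F$.
- For a set $J$ of indices, $t_J=\prod_{j\in J}t_j$, $[J]=1-t_J$ and $\pi(J)=\prod_{j\in J}[j]$.
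- A *monomial* is a number $\pm\prod t_j^{e_j}$. The sign $\doteq$ means equality up to a monomial. Note that $\overline{\pi(J)}\doteq\pi(J)$.
- Forms are linear in the first variable, and $h(x)=(x,x)$. Signs and signatures of a skew-hermitian form refer to its product with a fixed imaginary element.
- A number has *length at most $C$* in a set $Z$ if it is a sum of at most $C$ products of at most $C$ elements of $Z$. For vectors and matrices this refers to all entries. *Bounded* length means length bounded by an absolute constant.

## 2. Geometric Constructions from Hyperplane Arrangements

### 2.1. General set up and statement of the main result

Let $d\ge3$ and $\gcd(d,a_1,\dots,a_m)=1$. Let $V$ be the $\zeta_d$-eigenspace of $H^n(X,E)$. Since all $t_j\neq1$, it is identified with the locally finite homology of a rank one local system on the complement of the arrangement. It has dimension $\binom{m-2}{n}$ and carries a non-degenerate $(-1)^n$-hermitian intersection form. The monodromy group $\Gamma\subset U(V)$ of $\pi_1(\widetilde{\mathfrak M})$ preserves an $\mathcal O$-lattice $V_{\mathcal O}$.

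**Theorem 2.1.** There is an absolute constant $N$ such that $\Gamma$ has finite index in $U(V_{\mathcal O})$ whenever $m\ge N$ and $2\le n\le m-4$.

### 2.2. A special locus

As in [18, §2.3], mark $m$ points $1,\dots,m$ on $\mathbb P^1$. Let the $j$-th hyperplane of $\mathbb P^n=\mathrm{Sym}^n\mathbb P^1$ consist of the divisors containing $j$. Let $W$ be the eigenspace of the corresponding cover of $\mathbb P^1$. The Künneth formula gives $V=\wedge^nW$, and we normalise the form on $V$ to be the determinant form. Pure braids act on $V$ through $\Gamma$. Their scalar ambiguity is harmless, since rescaling $\ell_j$ shows that $\Gamma$ contains the scalar $t_j$.

An *arc* joins two marked points. It defines a vector of $W$ up to a monomial, and we use the same letter for the arc, the vector and the set of endpoints. A *chain through $J$* is a sequence of arcs forming a simple path with vertex set $J$. We recall some standard facts [3, 6, 10].

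Disjoint arcs are orthogonal. If two arcs meet only in one crossing, their product is $\doteq1$. If they meet only in a common endpoint $j$, it is $\doteq1/[j]$. These monomials are holonomies. Thus, if the arcs under consideration avoid a disc, we may assume that the $t_j$ in that disc occur only through their product. The Gram determinant of a chain through $J$ is $\pm[J]/\pi(J)$.

The twist about a disc with marked points $J$ fixes the arcs outside it and multiplies those inside by $t_J$. For a neighbourhood of an arc $\alpha$, the twist is
$$T_\alpha x=x\pm\pi(\alpha)(x,\alpha)\alpha .$$
Let $\alpha_1,\dots,\alpha_r$ be a chain through $J$, with $(x,\alpha_1)\doteq1$ and $(x,\alpha_i)=0$ for $i>1$. Then
$$T_{\alpha_r}\cdots T_{\alpha_1}x=x+\sum\theta_i\alpha_i,\qquad \theta_r\doteq\pi(J).\tag{1}$$

**Lemma 2.2.** The span of a chain through $r$ points has, at some real place $\sigma_0$ of $F$, at least $r/7-1$ positive and at least $r/7-1$ negative squares.

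*Proof.* Write $\sigma(t_j)=e^{2\pi i\mu_j}$ with $0<\mu_j<1$. The signature at $\sigma$ is $(\lceil\sum\mu_j\rceil-1,\lceil\sum(1-\mu_j)\rceil-1)$, up to order [3, 11]. Since $1-t_j$ is a nonzero algebraic integer, the mean of $|1-\sigma(t_j)|$ over $\sigma$ is at least $1$. So the mean of $\min(\mu_j,1-\mu_j)$ is at least $1/2\pi$. □

### 2.3. The Picard–Lefschetz reflections

**Proposition 2.3** (cf. [9] and [18, §3]). Let $\alpha_1,\dots,\alpha_n$ be a chain through $J$, and put $a=\alpha_1\wedge\dots\wedge\alpha_n$. Then $\Gamma$ contains the reflection
$$r_a(x)=x\pm\pi(J)(x,a)a,\qquad r_a(a)=t_Ja .$$

Indeed, after applying a braid we may assume that the marked points are real and that those in $J$ are consecutive. Then $a$ is the chamber of divisors with one point on each $\alpha_i$. This is a simplex whose closure meets only the hyperplanes in $J$. Move one face towards the opposite vertex, passing other degenerations by small complex detours. This exhibits $a$ as a vanishing cycle, and $r_a$ is the local monodromy.

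The $\Gamma$-translates of such vectors $a$ are called *roots*. Each root $b$ has a reflection $r_b\in\Gamma$, obtained by conjugation.

## 3. A Closure Property of Vanishing Cycles

In this section $m$ is large, and we assume:

**(A)** $2n\le m-2$, and there are a set $D$ of $n-1$ marked points and a disjoint pair $f_0$ with $t_D\ne1\ne t_{f_0}$.

### 3.1. Stored vectors

Enclose $D$ in a disc. Let $\omega$ be the exterior product of a chain through $D$ in this disc, with $\omega=1$ if $n=2$. Then $h(\omega)=\pm[D]/\pi(D)\neq0$.

Outside the disc, choose four disjoint sets of marked points:

- *chain points* and *service points*, bounded in number;
- *inner points* $I=I_1\sqcup I_2\sqcup I_3$;
- *outer points* $O=O_1\sqcup O_2\sqcup O_3$.

The *groups* $I_s$ and $O_s$ are indexed modulo $3$. Their sizes will be fixed in §5.2. In the service set and in each group, join about half of the points in pairs by mutually disjoint arcs, called *flags*.

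On the chain points, take an arc $c_1'$ and a disjoint chain $c_2,\dots,c_k$. Take a chain $\varepsilon_1,\dots,\varepsilon_r$ through $I$ which includes the inner flags, such that $\varepsilon_1$ crosses $c'_1$ once and $\varepsilon_r$ crosses $c_2$ once. Put
$$c_1=T_{\varepsilon_r}\cdots T_{\varepsilon_1}c_1',\qquad\lambda=\pi(I).$$
The Gram matrix of $c_1,\dots,c_k$ is tridiagonal. By (1), we can normalise its entries above the diagonal to be $(c_1,c_2)=\lambda$ and numbers $1/[j]$. Two consecutive leading minors cannot both vanish. So we can choose $k\in\{2000,2001\}$ and $k'\in\{180,181\}$ such that
$$W_0=\mathrm{span}(c_1,\dots,c_k)\quad\text{and}\quad S=\mathrm{span}(c_1,\dots,c_{k'})$$
are non-degenerate. The coordinates of $y\in W_0$ in this basis are denoted $y_l$.

A *cell* is a pair $(f,f')$ of flags in the same outer group. Arrange half of the flags of each outer group in disjoint cells, one of which has $f=f_0$. For each cell choose

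- an arc $\xi$ from $f$ to $D$ crossing $f'$ and $c_1'$ once;
- an arc $\xi'$ from $f'$ to $D$ crossing $f$ once.

Each of $\xi,\xi',c_1',c_2,\dots,c_k$ is also to cross two service flags of its own once, called its *ports*. The same ports serve for all cells. Apart from the intersections listed, these arcs meet no flag and no $\varepsilon_i$, and $\xi,\xi'$ avoid $c_1',c_2,\dots,c_k$. The $\varepsilon_i$ avoid all flags except the inner ones. We normalise $(\xi,c_1)=1$. The sphere
$$\mathbb S=\{y\in W_0:\ h(\xi+y)=h(\xi)\}$$
is then independent of the cell.

Put $g=f'\wedge\xi'\wedge\omega$ and $a(x)=f\wedge x\wedge\omega$. Both $g$ and $a(\xi)$ are roots, and we normalise $(g,a(\xi))=h(\omega)$. Then $r_{a(\xi)}g=g+\rho_f\,a(\xi)$, where $\rho_f=\pm\pi(f)[D]$. Define
$$v(y)=g+\rho_f\,a(\xi+y).$$
For $y\in W_0$ and $x\in E\xi+W_0$, expansion of the determinants gives
$$(a(y),g)=0,\qquad(a(y),a(x))=h(f)h(\omega)(y,x).\tag{2}$$
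So $h(v(y))=h(g)$ for $y\in\mathbb S$. We say that $y\in\mathbb S$ is *stored* in the cell if $v(y)\in\Gamma g$. The vector $0$ is stored in every cell.

### 3.2. Gates

Fix $j_0\in D$ and put $H=D\setminus\{j_0\}$. We may assume that the chain defining $\omega$ ends at $j_0$, as this changes $\omega$ only by a root of unity. In the rest of this section, **monomials involve only the $t_j$ with $j\notin H$**. Note that $t_H$ and $t_D$ are such monomials, because $\prod t_j=1$.

For a point $j$ lying on no flag, extend the chain through $H$ by a *leg* ending at $j$. Let $\omega_j$ be the exterior product of the extended chain, so that $\omega_{j_0}=\omega$. Legs are taken disjoint from the flags and, except at their origin, from each other. For $j\ne j'$ we have $(\omega_j,\omega_{j'})\doteq1/\pi(H)$. To see this, collapse a disc around $H$ to one marked point. The product is then the Gram determinant $\pm[H]/\pi(H)$ times a number $\doteq1/[H]$, and the case $t_H=1$ follows by continuity. If $n=2$, there are no legs and $\omega_j=1$.

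A *gate* is a root $\phi\wedge\eta\wedge\omega_j$, where $\phi$ is a flag. Its *tail* $\eta$ is obtained from an arc joining $\phi$ to the *foot* $j$ by twists which fix $\phi$ and $\omega_j$. Put $\langle\ ,\ \rangle=\pi(H)(\ ,\ )$ on $V$. The reflection in a gate $a$ is $x\mapsto x+\kappa\langle x,a\rangle a$, with $\kappa=\pm\pi(\phi)[j]$. For distinct flags and distinct feet, expansion along the row of $\phi$ and the column of $\phi'$ gives
$$\langle\phi\wedge\eta\wedge\omega_j,\ \phi'\wedge\eta'\wedge\omega_{j'}\rangle\doteq(\eta,\phi')(\phi,\eta').\tag{3}$$
Thus two gates are orthogonal unless *each* tail pairs nontrivially with the other flag. Crossings between tails play no role. This is where $n\ge2$ is used.

We need three kinds of roots. The arcs and discs in their construction exist because, at each step, the set to be avoided is a forest and has connected complement.

*Plain gates.* The tail is an arc crossing each flag of a given list once, and no other flag.

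*Multipliers.* Let two flags $\phi^-,\phi^+$ and a set $J$ with $|J|\geq 2$ be given. Start from a plain gate whose tail crosses $\phi^-$. Twist along a chain through $J$ whose first arc crosses the tail and whose last arc crosses $\phi^+$. By (1),
$$(\eta,\phi^-)\doteq1,\qquad(\eta,\phi^+)\doteq\pi(J).$$
Inverting the last twist changes the sign of the second monomial. To multiply this monomial by $t_i^{\pm1}$, twist about a disc containing $\phi^+$ and the point $i$, and untwist about $\phi^+$. We say that the gate *visits* these points $i$ and the points of $J$. Its tail is orthogonal to all other flags, except $\phi^\pm$ and the flags with a visited endpoint. A whole flag may be used in place of $i$, and it is then not visited.

*Readers.* Let $y$ be stored in a cell $(f,f')$, and let $\phi^\pm$ and $l$ be given. Choose disjoint arcs $\delta^\pm$ on four unused outer points. The arc $\delta^-$ crosses $\xi$ and $\phi^-$ once. The arc $\delta^+$ crosses $c_l$ (or $c_1'$, if $l=1$) and $\phi^+$ once. Otherwise they avoid the flags, the disc around $D$, and the arcs $\xi,c_1',c_2,\dots,c_k,\varepsilon_i$. The reader is the root $R=T_{\delta^+}T_{\delta^-}v(y)$.

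Let $a^\pm$ be plain gates with flags $\phi^\pm$, whose tails cross $f$ and not $f'$. Applying (3) to the two summands of $R$, we get
$$\langle a^-,R\rangle\,\kappa_R\,\langle R,a^+\rangle\doteq\pi(f)^2\pi(f')\pi(\delta^-)\pi(\delta^+)\cdot\rho y_l,\qquad \rho:=[j_0][D]^2 .\tag{4}$$
Exchanging $\phi^+$ and $\phi^-$ in the construction gives $\overline{\rho y_l}$ instead.

### 3.3. Prescribing intersection numbers

Fix a *target* cell $(f,f')$, with $f=\{p,q\}$. We treat two cases together.

- *Inner case.* Here $\Omega=I$. The set $Z$ consists of $\lambda$ and the monomials in which $t_p$ and $t_q$ have equal exponents.
- *Outer case.* Here $\Omega=O$. The set $Z$ consists of $\lambda$, $\pi(O)$, all monomials, and the numbers $\rho y_l$ and $\overline{\rho y_l}$ for every $y$ stored in all cells of some group.

Let $\Theta$ be the product of $[j]$ over the service points.

**Proposition 3.1.** Given $C$, suppose that the groups of $\Omega$ are large enough in terms of $C$. Prescribe, for $i=1,2$, the products
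$$\langle b_i,g\rangle,\quad\langle b_i,a(\xi)\rangle,\quad\langle b_i,a(c_l)\rangle\ (1\le l\le k),\quad\langle b_1,b_2\rangle$$
to be any numbers of the form $\Theta\,\pi(\Omega)^2(t_p^{-1}P_{-1}+P_0+t_pP_1)$, with the $P_e$ of length at most $C$ in $Z$. Then there are roots $b_1,b_2$ with these products. Their reflection coefficients $\kappa_1,\kappa_2$ are, up to sign, fixed products of three factors of $\Theta$.

*Proof.* We build two directed networks of roots, no two of which share a flag. The gates have distinct feet, different from $j_0$. The tail of a plain gate crosses exactly the flags of its neighbours, where for a reader we take the first flag of its cell.

Each network starts at a *source*, a plain gate on service points. It has one *terminal* for each prescribed product. A terminal is a plain gate whose flag is a port of $\xi'$, $\xi$ or $c_l$. Its tail also crosses $f'$ in the first case, and $f$ in the others. For $\langle b_1,b_2\rangle$, the first network has a terminal which is a neighbour of the second source. Each terminal is preceded by three *relays*, one for each exponent $e$. A relay is a plain gate on service points, modified by visiting $p$ as needed.

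Each term of each $P_e$ gets a *channel*. This is a path on points of $\Omega$ from the source to the appropriate relay. In a channel, each multiplier or reader lies between two plain gates of its own group. A multiplier in group $s$ may visit the points of $I_{s+1}\cup O_{s+1}$ and the points outside $I\cup O\cup H$. In the inner case, it uses $f$ only as a whole.

By (3), two roots of the networks which are not neighbours are orthogonal. Indeed, there are only three ways for a tail to pair with the flag of a non-neighbour:

- It belongs to a multiplier in group $s$. The flag of this multiplier pairs only with the tails of its neighbours and of multipliers in group $s-1$, and it visits none of these.
- It belongs to a reader, and the flag is a port or an inner flag. The tails of terminals avoid the cell of the reader, and the outer case uses no inner gates.
- It belongs to a relay or a terminal, and the flag is $f$ or $f'$. These flags are not used in the networks.

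Likewise $g$, $a(\xi)$ and $a(c_l)$ are orthogonal to every root of the networks except their own terminals. Although $c_1$ and $c_2$ may pair with inner flags, the tails of inner gates are orthogonal to $f$.

Let $b_i$ be obtained from the $i$-th source by applying the reflections in all other roots of its network, in an order compatible with the arrows. Each product in the statement is then a sum over the paths from the source through the relevant terminal. The weight of a path is the product of the pairings along it and of the coefficients $\kappa$ at its intermediate vertices.

It remains to choose the channels. The relay and the terminal contribute a monomial times a divisor of $\Theta$. We absorb the complementary divisor into $P_e$. For each factor $\rho y_l$ or $\overline{\rho y_l}$ of a term, we insert a reader, using a new cell in a group which stores $y$. For each factor $\lambda$ or $\pi(O)$, we insert three multipliers, with $J=I_{s+1}$ or $J=O_{s+1}$. Finally we insert two more multipliers in each group.

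By (3) and (4), the unwanted factors in the weight form a monomial times $\prod_{j\in\Omega}[j]^{e_j}$, with $0\le e_j\le2$. The exponents $e_j$ do not depend on the sets $J$ of the last six multipliers. We choose these sets so that every exponent becomes $2$.

The multipliers can now correct the sign and the remaining monomial, except for a power of $t_p$ in the inner case. In that case all arcs used before the relay avoid $f$. So this power is the same for all channels entering the relay, and the relay corrects it. The number of points of $\Omega$ used depends only on $C$. □

### 3.4. Moving a stored vector

**Proposition 3.2.** There is a number $\Theta'\neq0$, independent of the cell and of $C$, with the following property. Let the groups of $\Omega$ be large enough in terms of $C$. Let $y=0$ in the inner case, and let $y$ be stored in every cell in the outer case. If $y'\in\mathbb S$ and
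$$\frac{y'-y}{\Theta'\pi(\Omega)^6}\ \text{ has length at most }C\text{ in }Z,$$
then $y'$ is stored in the target cell. The number $\Theta'$ has bounded length in $\lambda$ and the monomials in $t_I,t_D,t_{j_0}$ and the variables of the chain and service points.

*Proof.* Put $\xi_0=\xi$ and $\xi_l=T_{c_l}\xi_{l-1}=\xi_{l-1}+\theta_lc_l$. All $\theta_l$ are nonzero. The vectors $a_l=a(\xi_l)$ are roots with coefficient $\kappa=\pm\pi(f)[j_0]$. Put
$$\gamma=r_{a_k}\cdots r_{a_0},\qquad v=v(y),\qquad v'=v(y'),\qquad z=\gamma^{-1}v'-v,\qquad\mu=\kappa_1\kappa_2\Theta\,\pi(\Omega)^2.$$
Both $v'-v$ and $z$ lie in the span of the $a_l$. We look for roots $b_1,b_2$ having the same products with each $a_l$, such that, with $c=\langle b_1,b_2\rangle$,
$$2\mu(1-\gamma)b_i=v'-v,\qquad\mu c=\langle z,b_i\rangle,\qquad\langle v,b_1\rangle=\frac{\mu}{\kappa_1},\qquad\langle v,b_2\rangle=\frac{\mu}{\kappa_2}-\mu c.\tag{5}$$

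Suppose they exist, and put $u=\mu(b_1+b_2)$. Then $v+u=v'+\gamma u$. Since $h(v)=h(v')$, this gives $\langle z,u\rangle+\langle u,z\rangle=0$. As $\langle z,u\rangle=2\mu\bar\mu c$, it follows that $\langle b_2,b_1\rangle=-c$. Substituting (5), we find
$$r_{b_2}r_{b_1}v=v+u,\qquad r_{\gamma b_1}r_{\gamma b_2}v'=v'+\gamma u .$$
Hence $v'\in\Gamma v$, as required.

To solve (5), note that $(\gamma-1)b=\sum\beta_la_l$, where
$$\beta_l=\kappa\Big(\langle b,a_l\rangle+\sum_{i<l}\beta_i\langle a_i,a_l\rangle\Big).$$
So the first equation is satisfied by an explicit choice of the $\langle b_i,a_l\rangle$, linear in $(y'-y)/\mu$. The second equation then gives $c$, and the last two give $\langle b_i,g\rangle$. By (2), the constants in these formulas are
$$\frac{\rho_f}{\kappa}=\pm\frac{[D]}{[j_0]},\qquad\kappa\langle g,a_l\rangle=\rho_f,\qquad\kappa\langle a_i,a_l\rangle=t_ft_D-1\pm[f][D]\big((\xi_i,\xi_l)-(\xi,\xi)\big).$$
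The variable $t_p$ therefore enters only through $t_f^{\pm1}$ and, linearly, through $\pi(f)=1-t_p-t_ft_p^{-1}+t_f$. Apart from the terms $\mu/\kappa_i$, each term contains a coordinate of $y'-y$ or its conjugate, and is divided at most by $\mu\bar\mu$. The other denominators come from $2$, $\theta_l$, $[j_0]$, $\rho$ and the $[j]$ of chain points.

Take for $\Theta'$ a large bounded power of the product of $\Theta$ and these denominators. Then all the required values have the form allowed in Proposition 3.1, with a length bound depending only on $C$. □

## 4. Two Algebraic Results

**Lemma 4.1.** Let $U\subset U'$ be non-degenerate hermitian spaces in characteristic zero, with $\dim U'=\dim U+1$. Assume that $\dim U\ge3$, or that $U$ is an anisotropic plane. An algebraic subgroup of $U(U')$ which contains $SU(U)$ and does not preserve $U$ contains $SU(U')$.

*Proof.* Over the fixed field of the involution, $\mathfrak{su}(U')$ is the sum of $\mathfrak{su}(U)$, a line, and the irreducible module $U$. A conjugate of $\mathfrak{su}(U)$ by an element moving $U$ has a nonzero component in the last summand. That summand generates $\mathfrak{su}(U')$. □

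### 4.1. Congruence subgroups and bounded length

In this subsection $Z$ consists of:

- the number $\lambda$;
- a group of roots of unity containing $-1,t_I,t_D,t_{j_0}$ and the variables of the chain points;
- the numbers $\rho y_l$ and $\overline{\rho y_l}$, for $y$ in some subset of $S\cap\mathbb S$.

**Proposition 4.2.** For every $C$ there is $C'$, depending only on $C$, with the following property. If $q\ne0$ has length at most $C$ in $Z$, then $S$ has a basis of vectors $y^{(i)}\in\mathbb S$ such that each $y^{(i)}/q$ has length at most $C'$ in $Z$.

*Proof.* Suppose not, and take an ultraproduct of counterexamples with $C'\to\infty$. Let $A$ be the subring of the resulting field generated by the limits of the following numbers and their conjugates:

- $\lambda$ and the roots of unity named above;
- the roots of unity used to write $q$;
- all coordinates of the vectors $\rho y$ used to write $q$.

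Let $K$ be its field of fractions, and view $S$ as $K^{k'}$. By Łoś's theorem, it suffices to find a basis in $\mathbb S\cap qA^{k'}$. Let $w\ne0$ be the orthogonal projection of $\xi$ to $S$. A vector $y\in S$ lies in $\mathbb S$ exactly when $h(w+y)=h(w)$.

If $S$ is isotropic, it is spanned by isotropic vectors $e$ with $(w,e)\neq0$. The vectors $s\bar s(w,e)e$ then do the job, for $s\in A$ sufficiently divisible. So assume that $S$ is anisotropic. For a subring $B\subset K$, let $G(B)$ be the group of unitary matrices over $B$.

*Step 1: the Zariski closure of $G(A)$ contains $SU(S)$.* Consider a disc around the chain $c_2,\dots,c_{k'}$. It has at least $180$ marked points. No nonempty set $J$ of them has $t_J=1$, for a chain through $J$ would span a degenerate subspace.

There are three of these points with $t_it_j$ and $t_jt_l$ both of order at least $6$, possibly infinite. Otherwise every triple contains a pair whose product is a $60$th root of unity. Among $60$ disjoint such pairs, some would have total product $1$.

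Take a chain through $i,j,l$ in the disc. Its two twists lie in $G(A)$ and act irreducibly on the plane $U$ spanned by the arcs. By the classification of algebraic subgroups of $PGL_2$, their Zariski closure contains $SU(U)$. As long as $U\ne S$, some $c_l$ lies in neither $U$ nor $U^\perp$. Lemma 4.1, applied with $T_{c_l}$, then replaces $U$ by $U+Kc_l$.

*Step 2: localisation.* Let $\Sigma$ be the set of $s\in A\setminus\{0\}$ such that $G(A)$ has a non-scalar element $\equiv1\bmod s\bar s$. The congruence subgroup of level $s\bar s$ is normal, so its closure then contains $SU(S)$. Taking commutators shows that $\Sigma$ is multiplicative. It also contains the divisors of its elements. Put $A'=\Sigma^{-1}A$.

We shall prove that $A'=K$. This finishes the proof, since the vectors $(\gamma-1)w$ span $S$ as $\gamma$ runs over any congruence subgroup of level in $\Sigma$. We use the following criterion.

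$(*)$ *Let $x\in A'$ be nonzero and associated to $\bar x$. If $G(A')$ has a non-scalar element $\equiv1\bmod x$, then $x$ is a unit of $A'$.*

To prove it, we may assume $x\in A$. The commutator of the given element with a suitable conjugate is a non-scalar $\beta\equiv1\bmod x\bar x$. Choose $s\in\Sigma$ clearing the denominators of $\beta^{-1}$ and $(\beta-1)/x\bar x$. For $\gamma\in G(A)$ with $\gamma\equiv1\bmod s^2$, the matrix
$$\beta\gamma\beta^{-1}-\gamma=\big((\beta-1)(\gamma-1)-(\gamma-1)(\beta-1)\big)\beta^{-1}$$
has entries in $x\bar xA$. By density, $\beta\gamma\beta^{-1}\gamma^{-1}$ is non-scalar for some such $\gamma$. So $x\in\Sigma$.

*Step 3: two reflections.* Let $1+X$ and $1+X'$ be reflections in $G(A')$, with eigenvalues $u,u'$ of order at least $6$. Assume their axes are distinct and not orthogonal. Then
$$\tau=\operatorname{tr}XX',\qquad\delta=(u-1)(u'-1)-\tau$$
are nonzero. We claim that they are units.

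Over the ring $\mathbb Z[u^{\pm1},u'^{\pm1},\tau]$ with independent variables, the relations
$$X^2=(u-1)X,\quad X'^2=(u'-1)X',\quad XX'X=\tau X,\quad X'XX'=\tau X'$$
define an algebra with basis $1,X,X',XX',X'X$. Reduce it modulo $\tau$ or $\delta$, and pass to the algebraic closure of the fraction field. In a simple module of dimension two we would have $\det(XX'-X'X)=\pm\tau\delta=0$, so $X$ and $X'$ would have a common eigenvector. Thus all simple modules have dimension one, and the unit group is solvable.

Hence some term of the derived series of $\langle1+X,1+X'\rangle$ is $\equiv1\bmod\tau\delta$. As in Step 1, this group is not solvable. The claim follows from $(*)$.

Apply the claim to the two twists of Step 1. The orthogonal projection onto their plane,
$$P=\big((u'-1)X+(u-1)X'-XX'-X'X\big)/\delta,$$
has entries in $A'$. For $u\in A'$ with $u\bar u=1$ and $u\ne1$, the matrix $1+(u-1)P$ and $(*)$ show that $u-1$ is a unit.

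*Step 4: projective geometry.* Let $\Pi$ be the set of lines in $S$ whose orthogonal projections have entries in $A'$. We identify a line with its projection. The set $\Pi$ is stable under $G(A')$, and by Step 3 it contains the lines $Kc_l$.

Let $P\ne P'$ lie in $\Pi$. Apply Step 3 to $1+(u-1)P$ and $1+(u-1)P'$, with $u$ of order at least $6$. It shows that $1-\operatorname{tr}PP'$ is a unit, and that $\operatorname{tr}PP'$ is a unit or zero. Hence $\Pi$ contains
$$(1-P)P'(1-P)/(1-\operatorname{tr}PP').$$
So the Gram–Schmidt process can be carried out within $\Pi$. The subspaces spanned by lines of $\Pi$ are therefore closed under sums and orthogonal complements, hence also under intersections.

By Step 1, $\Pi$ contains a projective frame consisting of orthogonal lines $P_1,\dots,P_{k'}$ and a unit point $P_0$. By von Staudt's construction, $\Pi=\mathbb P^{k'-1}(K')$ in the coordinates of this frame, for a subfield $K'\subset K$. If $P=(1:x:0:\dots:0)$, then
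$$x=\frac{\operatorname{tr}P_2PP_1P_0}{\operatorname{tr}P_1P\cdot\operatorname{tr}P_2P_0}.$$
Thus $K'\subset A'$. Every $P\in\Pi$ has image and kernel defined over $K'$, so all $\operatorname{tr}PP'$ lie in $K'$. Applying $1+(u-1)P_1$ to $P_0$ shows that $K'$ contains every $u\in A'$ with $u\bar u=1$.

*Step 5: conclusion.* The elements of $A'$ which are algebraic over $K'$ form a field $K''$. If $x\in A'$ and $0\ne x\bar x\in K''$, then $x/\bar x\in K'$, and so $x\in K''$.

The limits of roots of unity lie in $K''$, hence so do the $h(c_l)$. Comparing the lines $Kc_1$ and $Kc_2$ gives $\lambda\bar\lambda\in K''$, so $\lambda\in K''$. Thus $\rho$, the Gram matrix and $w$ are defined over $K''$.

Let $y$ be one of the vectors used to define $A$. Then $h(w+y)=h(w)$ is a unit, so the line of $w+y$ lies in $\Pi$. Comparing it with $Kc_l$ shows that $(w+y,c_l)$ and its conjugate lie in $K''$. So all generators of $A$ lie in $K''\subset A'$, and $A'=K$. □

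### 4.2. Enlarging an arithmetic subgroup

Fix a real place $\sigma_0$ of $F$. Call a non-degenerate subspace $U\subset V$ *full* for a group $\Gamma'\subset U(V)$ if two conditions hold: $U$ has Witt index at least $3$ at $\sigma_0$, and $\Gamma'$ contains a congruence subgroup of $SU(U)$. Here $U(U)$ acts trivially on $U^\perp$.

**Lemma 4.3.** Let $U$ be non-degenerate, of Witt index at least $3$ at $\sigma_0$. Suppose that $\Delta\subset\Gamma\cap U(U)$ contains a reflection and is normalised by an arithmetic subgroup of $SU(U)$. Then $U$ is full for $\Gamma$.

*Proof.* The group $\Delta$ is infinite and preserves a lattice. So it meets the arithmetic subgroup in an infinite normal subgroup. By Margulis' normal subgroup theorem [8], the latter has finite index.

For special unitary groups of hermitian forms in at least four variables over a quadratic extension, of real rank at least two, the congruence kernel is central by theorems of Rapinchuk and Tomanov. It is trivial here because $F$ has a real place at which the group is not simply connected. See [13, Theorems 2 and 3, and §5]. Hence every subgroup of finite index is a congruence subgroup. □

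**Proposition 4.4.** Let $U$ be full for $\Gamma'$. Let $U'\supset U$ be non-degenerate of dimension $\dim U+1$. If $\Gamma'\cap U(U')$ does not preserve $U$, then $U'$ is full for $\Gamma'$.

*Proof.* We work in $U'$, with $G=SU(U')$. We use Witt's theorem, the Hasse principle, and strong approximation away from $\sigma_0$ for special unitary groups and spheres which are indefinite at $\sigma_0$ [12].

Let $a$ span $U^\perp$. By Lemma 4.1, we can choose translates $b,c$ of $a$ under $\Gamma'\cap U(U')$ in general position. Let $a'$ be the projection of $c$ to $U$. We may assume that $a,b,c$ have nonzero Gram determinant, as do the pairs $(a,b)$, $(a,c)$, $(b,c)$ and $(a',b)$. The group $\Gamma'$ contains congruence subgroups of the stabilisers $G_a,G_b,G_c$.

Fix a lattice. Let $\mathcal P$ be a finite set of places of $F$ containing the real places other than $\sigma_0$, and the primes which are even, are ramified in $E$, or divide the levels of these subgroups. Enlarge $\mathcal P$ so that, at all other primes, the lattice is unimodular, contains $a,a',b,c$, and their norms and the above determinants are units.

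We show that $\Gamma'$ contains every $\gamma\in G(F)$ which is close to $1$ at $\mathcal P$ and integral at the other primes. This suffices. Indeed, by strong approximation and the connectedness of the real groups, such elements generate a congruence subgroup.

Put $x=\gamma c$. We first arrange that $x$ is not proportional to $a$ modulo any prime of $E$ outside $\mathcal P$. The number $(x,a')$ is close to $h(a')$, hence nonzero. Only its finitely many prime divisors can violate the condition. Modulo each of them, $G_{a'}\cap G_b$ moves the line of $a$ to more than two lines, and it preserves $(x,a')$. By strong approximation, we achieve the condition by multiplying $\gamma$ by an element of $\Gamma'\cap G_{a'}\cap G_b$ which is close to $1$ at $\mathcal P$.

Next consider the vectors $x'$ with
$$(x',a)=(x,a),\qquad(x',b)=(c,b),\qquad h(x')=h(c).$$
Their components in $\langle a,b\rangle^\perp$ form a sphere of nonzero radius. There are local solutions close to $c$ at $\mathcal P$, and solutions at $\sigma_0$. At every other prime there are integral solutions with primitive component in $\langle a,b\rangle^\perp$. Primitivity is automatic at almost all primes. So there is a global $x'$ with all these properties.

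Witt's theorem gives elements of $G_a$ carrying $x$ to $x'$, over $F$ and locally. At $\mathcal P$ they can be taken close to $1$. At the other primes they can be taken integral, since $x$ and $x'$ have primitive projections to $a^\perp$. Strong approximation for $G_a\cap G_x$ gives $\gamma_a\in\Gamma'\cap G_a$ with $\gamma_ax=x'$, satisfying these local conditions. In the same way we get $\gamma_b\in\Gamma'\cap G_b$ with $\gamma_bc=x'$. Then $\gamma_b^{-1}\gamma_a\gamma$ lies in the congruence subgroup of $G_c$, so $\gamma\in\Gamma'$. □

## 5. Proof of the Main Result

### 5.1. Three reductions

We use only the subgroup of $\Gamma$ generated by the scalars $t_j$, the pure braids and the reflections of Proposition 2.3.

**Claim 5.1.** We may assume $2n\le m-2$.

The Hodge star is an antilinear similitude $\wedge^nW\to\wedge^{m-2-n}W$ which commutes with braids up to scalars. It takes the root of a chain through $J$ to a multiple of the root of a disjoint chain through $J^c$. If $t_J\ne1$, the two reflections correspond, since $t_{J^c}=\bar t_J$. The general case follows by continuity in the $t_j$.

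**Claim 5.2.** It suffices to find one full subspace for $\Gamma$.

By Lemma 2.2, $W$ is indefinite at some place. So the Zariski closure of the pure braid group contains $SU(W)$ [11, §1.2], and the identity component of the closure of $\Gamma$ is irreducible on $V$. An irreducible semisimple Lie algebra normalised by a pseudo-reflection is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ [5, Theorem 1.4]. A full subspace excludes the last two cases. Hence the closure of $\Gamma$ contains $SU(V)$.

If $U\ne V$ is full, a general root $a$ therefore lies outside $U\cup U^\perp$ and makes $U+Ea$ non-degenerate. By Proposition 4.4, $U+Ea$ is full. By induction, $V$ is full. Determinants in $U(V_{\mathcal O})$ are roots of unity, so Theorem 2.1 follows.

**Claim 5.3.** We may assume (A).

Suppose first that $t_i\ne t_j$ for some $i,j$. If a pair of other points has product $\ne1$, take it as $f_0$. Otherwise all other variables equal $-1$, so that $t_i,t_j\neq\pm1$, and we let $f_0$ consist of $i$ and one of the other points. In both cases the variables outside $f_0$ are not all equal. Exchanging one point if necessary, we find $D$ with $t_D\ne1$.

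If all $t_j$ are equal, (A) holds unless $d\mid n-1$. In that case $m-2\ge2d$. Now $W$ is the reduced Burau representation on $m-1$ strands at a primitive $d$-th root of unity. For $d\geq 3$ and $m-2\ge2d$, its image is arithmetic by Venkataramana [16].

Let $\omega'$ be the exterior product of a chain through $n$ points. This chain spans a non-degenerate space, since $d\nmid n$. Let $W'$ be its orthogonal complement, and put $U=\omega'\wedge W'$. Extending the chain by one arc gives a root in $U$. The group $\Gamma\cap U(U)$ is normalised by an arithmetic subgroup of $SU(W')=SU(U)$. By Lemmas 2.2 and 4.3, $U$ is full.

### 5.2. Reaching every scalar

We now use the configuration of Section 3. The following procedure will be applied in both cases of Proposition 3.2.

*The shortening procedure.* Let $Z$ be as in §4.1. Let $\Phi\ni1$ be a finite set of unitary maps of $S$ fixing the projection $w$ of $\xi$. Suppose that $\Lambda\ne0$ and the matrices $Y\gamma$, for $\gamma\in\Phi$, have length at most $C$, where $Y\ne0$.

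Apply Proposition 4.2 with $q=\Lambda Y$. All the vectors $\gamma y^{(i)}$ lie in $\mathbb S$, and the length of $\gamma y^{(i)}/\Lambda$ is bounded in terms of $C$. Let $M$ be the matrix with columns $\rho y^{(i)}$, and put $Y'=\det M\ne0$. Then
$$Y'\gamma=(\gamma M)\operatorname{adj}M .$$
This has *absolutely* bounded length in the coordinates of the $\rho\gamma y^{(i)}$. So once these vectors are stored, $\Phi$ has a common denominator $Y'$ for which the lengths no longer depend on $C$ or on $\Phi$.

The procedure applies in particular to a quotient $z'/z$ of two numbers of length at most $C$. Put $e=zc_3+z'c_4$, which is orthogonal to $w$. Take $\Phi=\{1,\gamma\}$, where
$$\gamma x=x+\frac{2(x,e)}{2-h(e)}\,e .$$
This map is unitary, and the denominator is nonzero because $h(e)$ is imaginary. Two entries of a nonzero column of $Y'(\gamma-1)$ have quotient $z'/z$. Thus, after storing, $z'/z$ is a quotient of two numbers of length at most $C_0$, an absolute constant. We call this *recording* $z'/z$.

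*First stage.* Use the inner case, with $\Lambda=\Theta'\lambda^6$. To treat all cells of group $s$ at once, let $Z$ consist of $\lambda$ and the monomials whose exponents are constant on $O_s$. We record $\pi(O_{s+1})$ in all cells of group $s$. For each $j\in D$ we also record $t_j$, taking $j_0=j$. This is possible once the inner groups are large enough in terms of $|O|$. The lengths involved do not depend on $I$, because $\lambda$ is an element of $Z$.

*Second stage.* Now fix $j_0$ and let $Z$ be the set of the outer case. Let $Z_S\subset Z$ be obtained by omitting $\pi(O)$ and using only stored vectors lying in $S$. Proposition 4.2 applies to $Z_S$.

By the first stage, there are $Y_s\ne0$ such that $Y_s$ and $Y_s\pi(O_{s+1})$ have bounded length in $Z_S$. Hence so does
$$\Lambda=\Theta'\,\pi(O)^6(Y_1Y_2Y_3)^6 .$$
Let $\mathcal Y$ be the set of vectors stored in every cell. Proposition 3.2 gives
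$$y\in\mathcal Y,\quad y'\in\mathbb S,\quad(y'-y)/\Lambda\text{ of length at most }C\text{ in }Z\quad\Longrightarrow\quad y'\in\mathcal Y.\tag{6}$$

The bound on the length of $\Lambda$ does not depend on the sizes of $I$ and $O$. Consequently one absolute constant $C$ suffices for all uses of (6) below. We choose the size of $O$ for this $C$, and then the size of $I$ for the first stage. Finally we choose $N$ so that there are enough marked points outside $D$. All these choices are absolute.

**Lemma 5.1.** For every finite set $\Psi\subset E$, there is $Y\ne0$ such that $Y$ and all $Yx$, for $x\in\Psi$, have bounded length in $Z_S$.

*Proof.* Let $\mathcal K$ be the set of quotients of numbers of length at most $C_0$ in $Z_S$. The sum, difference or product of two elements of $\mathcal K$ is a quotient of numbers of bounded length. Recording it by means of (6) shows that it lies in $\mathcal K$. So $\mathcal K$ is a field. It contains every $t_j$, by the first stage if $j\in D$. Hence $\mathcal K=E$.

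Multiplying denominators now proves the lemma for sets of bounded size. In particular it holds for the entries of one unitary map of $S$ fixing $w$. It follows for the entries of any finite set of such maps: adjoin them one at a time, and apply the shortening procedure after each step.

Finally, choose orthogonal non-isotropic vectors $e_1,e_2,e_3\in S\cap w^\perp$. If $x\in E$ is small at all infinite places, the plane spanned by $e_1,e_3$ represents $h(e_1)-x\bar x\,h(e_2)$, by Hasse–Minkowski. By Witt's theorem, $x$ is then the $e_2$-coefficient of $\gamma e_1$, for a unitary $\gamma$ fixing $w$. This coefficient is a fixed linear form in the entries of $\gamma$, with boundedly many coefficients. Multiplying $\Psi\cup\{1\}$ by a small rational number completes the proof. □

### 5.3. A full subspace

Choose $\sigma_0$ by Lemma 2.2 for the chain $c_2,\dots,c_k$. Then $W_0$ has Witt index greater than $280$ at $\sigma_0$. At every other real place, one sign occurs at least $1000$ times.

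By weak approximation, there is a subspace $U\subset W_0\cap\xi^\perp$ with the following properties:

- it has signature $(4,4)$ at $\sigma_0$ and is definite at all other real places;
- it has an orthogonal basis whose first vector $u_0$ is not orthogonal to $S$, and whose other vectors are orthogonal to $S$.

Fix a norm $\|\cdot\|$ on $U$ at $\sigma_0$. Choose a non-isotropic $e\in U$ and a plane $U_1\subset U\cap e^\perp$ which is definite at $\sigma_0$, of sign opposite to that of $e$. Let $\ell(x)=(x,e)/h(e)$.

**Lemma 5.2.** There are a lattice $L\subset U$ containing $u_0$, and constants $\delta,M>0$, with the following property. Put $Q=\{u\in L:h(u)=h(u_0)\}$. Let $x\in\mathcal O$ satisfy $|x|_{\sigma_0}\ge M$, and $|x|_\sigma\le\delta$ at the other real places. Then $x=\ell(u)$ for some $u\in Q$ with $\|u\|\le M|x|_{\sigma_0}$.

*Proof.* For small $\delta$ and large $M$, the number $h(u_0)-x\bar x\,h(e)$ has the sign of $U_1$ at every real place. So it equals $h(\beta)$ for some $\beta$ in $U_1$, which is a quaternary quadratic space over $F$. These numbers lie in a fixed fractional ideal $\mathfrak a$, so $\beta$ lies in an $\mathfrak a$-maximal lattice. Such lattices fall into finitely many isometry classes. We may therefore take $\beta$ in one fixed lattice. Put $u=xe+\beta$. The bound on $\|u\|$ holds because $U_1$ is definite at $\sigma_0$. □

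**Proposition 5.3.** There are $Y\in E^*$ and $\alpha\in W_0\cap U^\perp$ such that $\alpha+YQ\subset\mathcal Y$.

*Proof.* Let $e_1,\dots,e_8$ be a basis of $U$. By Lemma 5.1, choose $Y_0\neq0$ such that the vectors $Y_0e_i$ and $Y_0\rho^{-1}\ell(c_l)e_i$ have bounded length.

The set $Z$ is unbounded at $\sigma_0$. Indeed, the twists $T_{c_l}$ fix $f,f',\xi'$ and $\omega$. So $\gamma\xi-\xi\in\mathcal Y$ for every $\gamma$ in the group they generate. This group acts irreducibly on $W_0$ and preserves an indefinite form at $\sigma_0$, so it has no bounded nonzero orbit. Choose $z\in Z$ such that $\nu=\Lambda Y_0z$ is very large at $\sigma_0$.

The set $Q$ is bounded at the other real places, and it meets finitely many classes modulo $\nu\sum\mathcal Oe_i$. So there is a finite set $Q_0\subset Q$ such that every $u\in Q$ can be written as
$$u=u'+\nu\sum x_ie_i,\qquad u'\in Q_0,\quad x_i\in\mathcal O,\quad|x_i|_\sigma\le\delta\ \ (\sigma\ne\sigma_0).\tag{7}$$
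Let $R$ be the maximum of $\|\cdot\|$ on $Q_0$. If $\|u\|>R$, then $\|u-u'\|\le2\|u\|$. Since $\nu$ is large, this gives $M|x_i|_{\sigma_0}\le\|u\|/2$.

There are finitely many $u\in Q$ with $\|u\|\le R$. There are also finitely many $x\in\mathcal O$ with $|x|_{\sigma_0}<M$ and $|x|_\sigma\le\delta$ elsewhere. Call these $u$ and $x$ *small*. Put $\ell_0(y)=(y,u_0)/h(u_0)$. By Lemma 5.1, the entries of the linear maps
$$y\mapsto\ell_0(y)(u-u_0),\qquad y\mapsto\ell_0(y)x,$$
for all small $u$ and $x$, have a common denominator $Y_*$ as in that lemma.

By Proposition 4.2, there is $y\in S\cap\mathbb S$ such that $y/(\Lambda Y_*)$ has bounded length and $Y:=\ell_0(y)\ne0$. The projection of $y$ to $U$ is $Yu_0$, so $\alpha=y-Yu_0$ is orthogonal to $U$. Hence $\alpha+YQ\subset\mathbb S$.

For small $u$, the vector $\alpha+Yu=y+Y(u-u_0)$ is $\Lambda$ times a vector of bounded length. So it lies in $\mathcal Y$, by (6). For small $x$, the number $Yx$ has bounded length.

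We now argue by induction on $\|u\|$. Let $\|u\|>R$, and write $u$ as in (7). Each $x_i$ is either small, or equal to $\ell(u_i)$ with $u_i\in Q$ and $\|u_i\|\le\|u\|/2$. In the second case $Yx_i=\ell(\alpha+Yu_i)$, and $\alpha+Yu_i\in\mathcal Y$ by induction. In both cases $Y_0(Yx_i)e_i$ has bounded length in $Z$. Since
$$(\alpha+Yu)-(\alpha+Yu')=\Lambda\,z\sum Y_0(Yx_i)e_i ,$$
(6) shows that $\alpha+Yu\in\mathcal Y$. □

### 5.4. Proof of Theorem 2.1

Use the cell with $f=f_0$, so that $h(f)\ne0$. By (2), the map $u\mapsto\rho_fY\,a(u)$ is a similitude of $U$ onto a subspace of $V$, which we identify with $U$. The vector $v_*=v(\alpha)$ is orthogonal to it. By Proposition 5.3, $v_*+u$ is a root for every $u\in Q$. In particular, the orbit of $v_*+u_0$ under an arithmetic subgroup $\Gamma_U$ of $SU(U)$ consists of roots.

We may assume $h(v_*)\ne0$. Otherwise, replace $U$ by a non-degenerate hyperplane in $U$ which neither contains $u_0$ nor is orthogonal to it, and add the normal component of $u_0$ to $v_*$. The Witt index at $\sigma_0$ remains at least $3$. We take $\Gamma_U$ to be a congruence subgroup.

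Put $U'=U\oplus Ev_*$. Let $\Delta\subset\Gamma\cap U(U')$ be generated by the reflections in the roots of this orbit. It is normalised by $\Gamma_U$, and it does not preserve $U$. By Proposition 4.4, $U'$ is full for the group $\Delta\Gamma_U$. So $\Delta$ is normalised by an arithmetic subgroup of $SU(U')$. By Lemma 4.3, $U'$ is full for $\Gamma$, and Claim 5.2 completes the proof. □

### 5.5. Proofs of Theorem 1.1 and Corollary 1.2

If $d$ is prime, the primitive part of $H^n(X,\mathbb Q)$ is the $\mathbb Q$-space underlying $V$. Its isometries commuting with the deck transformations form $U(V)$. So Theorem 1.1 follows from Theorem 2.1.

In Corollary 1.2 we have $\sum a_j/d=1$. So $W$, and hence $V$, is definite at one real place of $F$. Therefore $U(V)$ is anisotropic, and its arithmetic subgroups are cocompact. The real rank is at least $3$, because $V$ is full. □
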